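\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sG}{\mathscr G}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fs}{\mathfrak s}
\newcommand{\vep}{\varepsilon}
\newcommand{\bo}{\mathbf 1}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

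\title[Curvatures near a Fixed Circle]{On the Local-Global Conjecture near a Fixed Circle of an Apollonian Gasket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a primitive integral Apollonian gasket, almost every admissible integer is the curvature of a circle at most two tangencies away from any prescribed circle. One tangency is not enough. We bound the number of exceptions up to $N$ at each distance $k\ge2$, uniformly in $k$, the circle and the gasket. For $k$ of size $\log N$, this bound contains the power saving of Bourgain and Kontorovich. For fixed $k$, we determine exactly when density one sets in. The proof uses no spectral theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Local-Global Conjecture}\

Throughout, $\sG$ is a bounded Apollonian gasket which is integral and primitive. Thus the curvatures $b(C)$ of its circles (negative for the outer circle) are integers with no common factor. Write $\sB$ for the set of these curvatures. Let $\sA$ be the set of \emph{admissible} integers, those congruent to an element of $\sB$ modulo every $q\ge1$. By a theorem of Fuchs \cite{Fu}, $\sA$ is a union of residue classes modulo $24$.

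It was conjectured in \cite{GLMWY,FS} that all large elements of $\sA$ lie in $\sB$. Haag, Kertzer, Rickards and Stange \cite{HKRS} disproved this: many gaskets miss whole families $\{um^2\}$ or $\{um^4\}$. They proposed the following correction.

\begin{conj}[\cite{HKRS}]\label{conj}
Apart from the quadratic and quartic families listed in \cite{HKRS}, only finitely many positive admissible integers are missing from $\sB$.
\end{conj}

Bourgain and Kontorovich \cite{BK} proved that, for a fixed gasket and some $\eta>0$,
\begin{equation}\label{eq:BK}
\#\{1\le n\le N:n\in\sA\setminus\sB\}\ll_{\sG}N^{1-\eta}.
\end{equation}
We strengthen their theorem by controlling where in the gasket the curvatures are found. Let $d(C,D)$ be the distance in the graph whose vertices are the circles of $\sG$ and whose edges are the tangencies, and put
\[
\sB_k(C):=\{b(D):d(C,D)\le k\}.
\]

\begin{thm}\label{thm:main}
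For every circle $C$ of $\sG$, almost every positive admissible integer lies in $\sB_2(C)$. More precisely, there is an absolute constant $c$ such that for all $k\ge2$, $N\ge2$ and $0<\vep<1$,
\begin{equation}\label{eq:main}
\#\{1\le n\le N:n\in\sA\setminus\sB_k(C)\}\ll_\vep\frac N{W_k^{1-\vep}},
\qquad
W_k:=\frac1{|b(C)|}\left(\frac{\log N}{ck}\right)^{k-1}.
\end{equation}
The implied constant depends only on $\vep$.
\end{thm}

Taking $k=\lfloor(\log N)/(ec)\rfloor$ gives $O(|b(C)|N^{1-\eta})$ exceptions, with absolute constants. So \eqref{eq:main} contains \eqref{eq:BK}, in a form which is uniform in the gasket. At the other end, consider the gasket generated by $(-11,21,24,28)$, which has six admissible classes modulo $24$. For any one of its circles $C$, we get
\[
\#(\sB_2(C)\cap[1,N])=\frac N4\Big(1+O_{C,\vep}\big((\log N)^{-1+\vep}\big)\Big).
\]

The distance two is optimal. Indeed, the curvatures of two tangent circles add up to a sum of two squares, so $\sB_1(C)$ has density zero. The range of $N$ in which Theorem \ref{thm:main} yields density one is optimal as well, in the following sense.

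\begin{thm}\label{thm:sharp}
Fix $k\ge2$. Let $N\to\infty$, and allow $\sG$ and $C$ to vary with $N$. The proportion of admissible integers in $[1,N]$ which lie in $\sB_k(C)$ tends to one if and only if
\[
V:=\max_{d(C,D)\le k-2}\frac{(\log N)^{k-1-d(C,D)}}{|b(D)|}\longrightarrow\infty.
\]
If $V\to0$, the proportion tends to zero.
\end{thm}

For $k=2$ the criterion is simply $b(C)=o(\log N)$.

Earlier work fits into this picture as follows. Graham, Lagarias, Mallows, Wilks and Yan \cite{GLMWY} found $\gg N^{1/2}$ distinct curvatures up to $N$ among the circles touching two given ones. Sarnak \cite{Sa} obtained $\gg N/\sqrt{\log N}$ from $\sB_1(C)$. Bourgain and Fuchs \cite{BF} passed to distance two and obtained a positive proportion. The step to density one in \cite{BK} used a large norm ball in the Apollonian group, and hence circles at unbounded distance from any fixed one. That method was carried over to other packings in \cite{Zh,FSZ}. Theorem \ref{thm:main} shows that the two layers of \cite{BF} already give density one.

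We do not prove Conjecture \ref{conj}, and we claim no numerical improvement of $\eta$. For fixed $k$, our saving is only a power of $\log N$.

\subsection{Methods}\

As in \cite{BF,Bo,BK}, we average Sarnak's shifted binary forms over a family of circles and estimate a second moment. As in \cite{Bo,BK}, forms with different shifts are separated by Kloosterman sums. Our family consists of the small circles touching a member of an \emph{arbitrary} set $\cF$. Its distribution in residue classes is then a problem about planar lattice points. This replaces both the spectral gap and the infinite volume counting of \cite{BK}.

The price is that the variance may be small only by a slowly growing factor, so we cannot lose even a logarithm. Two points then need care. First, the singular series does not converge absolutely. We bound a truncation of it from below using a smooth cutoff in $\log q$, a device familiar from \cite[Appendix D]{GT}. Second, two circles of equal curvature are strongly correlated when their lattices are related by a rotation of small height. We show that, unless the curvature lies on one of a few conics, such a relation is inherited from the circles of $\cF$ which they touch. This makes the sum over rotations converge.

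\subsection{Plan for the Paper}\

In \S\ref{sec:prelim} we translate tangency into the language of Gaussian lattices. In \S\ref{sec:setup} we reduce Theorem \ref{thm:main} to a lower bound for a main term and a mean square bound for an error term. After some lemmata in \S\ref{sec:lems}, the first is proved in \S\ref{sec:mainterm} and the second in \S\S\ref{sec:off}--\ref{sec:diag}. Theorem \ref{thm:sharp} is proved in \S\ref{sec:sharp}.

\subsection{Notation}\

Implied constants are absolute unless indicated otherwise, except that they may depend on an arbitrarily small $\vep>0$. In particular they never depend on $\sG$. We write $e_q(x)=e^{2\pi ix/q}$ and $\psi(n)=n\prod_{p\mid n}(1+1/p)$. The nontrivial character modulo $4$ is $\chi$, and $\omega(n)$ counts the prime divisors of $n$. For a prime $p$, put $p^*=p$ if $p$ is odd, and $2^*=8$. Haar measures on $\Z_p$ and on $\Z_p[i]:=\Z[i]\otimes\Z_p$ have mass one.

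A vector of a lattice is \emph{primitive} if it belongs to a basis of that lattice. A Gaussian integer is \emph{visible} if it is primitive in $\Z[i]$. A visible element of a sublattice is primitive there, but the converse can fail.

\section{Preliminaries: Circles and Lattices}\label{sec:prelim}

\subsection{Descartes Quadruples and Gaussian Lattices}\

Let $C$ be the first of four mutually tangent circles of $\sG$, with curvatures $(a,b_1,b_2,b_3)$. Put
\begin{equation}\label{eq:form}
f(x,y)=(a+b_1)x^2+(a+b_1-b_2+b_3)xy+(a+b_3)y^2.
\end{equation}
We use the following facts from \cite{GLMWY,Sa}; see also \cite{HKRS}. The form $f$ is primitive and positive definite, of discriminant $-4a^2$. The circles tangent to $C$ correspond bijectively to the primitive vectors $\pm v\in\Z^2$, and have curvatures $f(v)-a$. Each basis $(v,v')$ gives a quadruple beginning with $C$, whose second and fourth circles correspond to $v$ and $v'$, and whose form is $f$ written in this basis. All quadruples beginning with $C$ arise in this way.

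It is convenient to realize these forms inside $\Z[i]$, as in \cite{St,HKRS}. Call a sublattice $\Lambda\subset\Z[i]$ of finite index $e$ \emph{proper} if it generates the unit ideal. Then $\Z[i]/\Lambda$ is cyclic, and $\Lambda=\Z\xi+e\Z[i]$ with $\xi$ invertible modulo $e$. It follows that
\begin{equation}\label{eq:gen}
\beta\in\Lambda\text{ visible}\quad\Longrightarrow\quad
\beta\text{ is coprime to }e\ \text{ and }\ \Lambda=\Z\beta+e\Z[i].
\end{equation}
A \emph{lattice of $C$} is a proper lattice on which $|\cdot|^2$ is equivalent to $f$. It has index $|a|$. Such a lattice exists: take an invertible ideal of $\Z[ai]$ corresponding to $f$, and divide it by a generator of the ideal which it spans in $\Z[i]$. We fix a lattice $\Lambda_C$ for each circle.

\begin{lem}\label{lem:step}
Let $(\alpha,\delta)$ be a basis of $\Lambda_C$ with $\im(\bar\alpha\delta)=a$. The circle tangent to $C$ which corresponds to $\alpha$ has curvature $b=|\alpha|^2-a$, and
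\begin{equation}\label{eq:child}
\Lambda(C,\alpha):=\Z\alpha+\Z(\delta-i\alpha)
\end{equation}
is a lattice of that circle. The data $b$, $\alpha$ and $\Lambda(C,\alpha)$ determine $a$ and $\Lambda_C$.
\end{lem}

\begin{proof}
Interchanging $a$ and $b_1=b$ in \eqref{eq:form} adds $b-a$ to the last coefficient and fixes the other two. Replacing $\delta$ by $\delta-i\alpha$ has the same effect on the norm form, and does not change the ideal generated. Finally, $\delta'=\delta-i\alpha$ is determined modulo $\Z\alpha$ by the condition $\im(\bar\alpha\delta')=-b$, and $\Lambda_C=\Z\alpha+\Z(\delta'+i\alpha)$.
\end{proof}

\begin{lem}\label{lem:six}
At most six circles of $\sG$ have a given curvature and a given lattice. Consequently, for $A\ge1$,
\begin{equation}\label{eq:few}
\#\{C:|b(C)|\le A\}\ll A^2,\qquad \sum_{|b(C)|\le A}\frac1{|b(C)|}\ll A.
\end{equation}
\end{lem}

\begin{proof}
Two such circles begin quadruples with the same curvatures, so an isometry of $\sG$ carries one to the other. An isometry fixes the outer circle and permutes the largest circles tangent to it. There are at most three of these, since they correspond to shortest vectors, and each is fixed by at most two isometries. For \eqref{eq:few}, note that there are at most $\psi(e)$ proper lattices of index $e$.
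\end{proof}

\subsection{Counting Neighbors}\

A lattice $\Lambda\subset\C$ of covolume $e$ satisfies
\begin{equation}\label{eq:prim}
\#\{\alpha\in\Lambda\text{ primitive}:|\alpha|^2\le t\}\ll1+t/e.
\end{equation}
Indeed, if these vectors are not all parallel, order them by argument. Consecutive ones then span disjoint triangles of area at least $e/2$ inside the disc. In particular,
\begin{equation}\label{eq:nbrs}
\#\{D\text{ tangent to }C:b(D)\le B\}\ll B/|b(C)|\qquad(B\ge|b(C)|).
\end{equation}

For a function $\phi$ on $\Lambda/m\Lambda$, let $\av(\phi)$ be its average over the \emph{primitive classes}, meaning those of order $m$.

\begin{lem}\label{lem:equi}
Suppose that $|\alpha|^2\ge\ell>0$ for all nonzero $\alpha\in\Lambda$, and that $|\phi|\le1$. For $t\ge\ell$,
\[
\sum_{\substack{\alpha\text{ primitive}\\|\alpha|^2\le t}}\phi(\alpha)
=\frac{6t}{\pi e}\av(\phi)+O\big(m^2(t/\ell)^{2/3}\big).
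\]
Hence if $\Lambda\subset\Z[i]$ and $T\ge2$, then
\begin{equation}\label{eq:harm}
\sum_{\substack{\alpha\text{ primitive}\\T<|\alpha|^2\le T^2}}\frac{\phi(\alpha)}{|\alpha|^2}
=\frac{6\log T}{\pi e}\av(\phi)+O(m^2T^{-1/3}).
\end{equation}
\end{lem}

\begin{proof}
In a reduced basis, the region is an ellipse of area $\pi t/e$ inside a disc of radius $Y\asymp(t/\ell)^{1/2}$. For $d\le Y$, the sum of $\phi$ over the nonzero multiples of $d$ in the region is $\pi t/(ed^2)$ times the mean of $\phi(d\,\cdot)$, with error $O(m^2Y/d)$. M\"obius inversion gives the first claim, and partial summation the second.
\end{proof}

Call a circle of curvature $b>0$ \emph{round} if Lemma \ref{lem:equi} applies to its lattice with $\ell=b/2$. We have:
\begin{equation}\label{eq:round}
\text{if $D$ touches $C$ and }-b(D)/2\le b(C)\le b(D),\text{ then $D$ is round.}
\end{equation}
Indeed, with $b=b(D)$, the lattice of $D$ has a primitive vector $\alpha$ with $b/2\le|\alpha|^2\le2b$. Any vector $\beta$ not parallel to it has $|\alpha||\beta|\ge b$.

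\subsection{Congruence Conditions}\

The residues of $\sB$ modulo $8$ form one of the sets $\{0,1,4\}$, $\{0,4,5\}$, $\{2,3,6,7\}$. Modulo $3$ they form $\{0,1\}$ or $\{0,2\}$; see \cite{HKRS}.

Let $\Lambda$ be proper of index $e$. Let $\Lambda_p^{\rm vis}$ be the set of elements of $\Lambda\otimes\Z_p$ outside $p\Z_p[i]$. Then
\begin{equation}\label{eq:vol}
\prod_p\vol(\Lambda_p^{\rm vis})=\frac6{\pi^2\psi(e)}.
\end{equation}

\begin{lem}\label{lem:law}
For $\beta$ uniform in $\Lambda_p^{\rm vis}$, the norm $\beta\bar\beta$ has a density $\sigma_{\Lambda,p}$ on $\Z_p$, of period $p^*$. It is described as follows.
\begin{enumerate}
\item If $p\nmid2e$, then $\sigma_{\Lambda,p}(x)=1+\dfrac{\chi(p)}{p+\chi(p)}\,(p\bo_{p\mid x}-1)$.
\item If $p\mid e$ is odd, the norm is uniform on one square class of units.
\item If $p=2\nmid e$, the norm is uniform on $1+4\Z_2$ with probability $2/3$, and uniform on $2+8\Z_2$ with probability $1/3$.
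\item If $p=2\,\|\,e$, the norm is uniform on $1+4\Z_2$. If $p=2$ and $4\mid e$, it is uniform on one of $1+8\Z_2$, $5+8\Z_2$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), count the nonzero solutions modulo $p$ and apply Hensel's lemma. In (3), $\beta$ is a unit or $1+i$ times a unit, and the norm maps the units onto $1+4\Z_2$. If $p\mid e$, then $\Lambda_p^{\rm vis}=\xi\,\Z_p[ei]^\times$. The norm is therefore uniform on a coset of the group of units of the form $x^2+e^2y^2$. This gives (2) and (4).
\end{proof}

\section{Setup and Outline of the Proof}\label{sec:setup}

\subsection{Reduction to Two Tangencies}\

Theorem \ref{thm:main} follows from a statement about an arbitrary set of circles, in which only the sum of the radii matters.

\begin{thm}\label{thm:F}
There is an absolute constant $\theta>0$ with the following property. Let $N\ge2$, let $\cF$ be a nonempty set of circles of $\sG$ with $|b(C)|\le N^\theta$, and put
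\begin{equation}\label{eq:W}
W:=\log N\sum_{C\in\cF}\frac1{|b(C)|}.
\end{equation}
Then all but $O(NW^{-1+\vep})$ admissible integers in $[1,N]$ lie in $\bigcup_{C\in\cF}\sB_2(C)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:F}]
Let $a=b(C)$, and take $c$ large in terms of $\theta$. We may assume $W_k>1$. Then $\log N>ck$ and
\[
|a|\le\big((\log N)/(ck)\big)^k\le N^{1/c}\le N^{\theta/12}.
\]
If $k=2$, take $\cF=\{C\}$.

For $k\ge3$, put $T_1=N^{\theta/4}$ and $Y=N^{\theta/(4k)}$. Note that $\log Y>c\theta/4$ is large. Let $\cF_1$ consist of the circles $D$ tangent to $C$ with $T_1<a+b(D)\le T_1^2$. Let $\cF_{j+1}$ consist of the circles $D'$ which touch some $D\in\cF_j$ with $b(D)<b(D')\le Yb(D)$. All these circles are round, by \eqref{eq:round}.

Write $\Sigma_j$ for the sum of the radii in $\cF_j$. By \eqref{eq:harm}, $\Sigma_1\gg(\log Y)/|a|$. By Lemma \ref{lem:equi} and partial summation, the radii of the $D'$ arising from a given $D$ add up to
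\[
\big(\tfrac3\pi\log Y+O(1)\big)/b(D).
\]
Each $D'$ arises from $O(1)$ circles $D$, by \eqref{eq:nbrs}. Hence $\Sigma_{j+1}\gg\Sigma_j\log Y$, and so $\Sigma_{k-2}\log N\ge W_k$ if $c$ is large enough.

The circles of $\cF_{k-2}$ have curvature at most $2T_1^2Y^k\le N^\theta$, and lie within distance $k-2$ of $C$. Apply Theorem \ref{thm:F} to this set.
\end{proof}

\subsection{Introducing the Representation Function}\

Let $u\ge2$ be an absolute constant, to be chosen in Lemma \ref{lem:trunc}, and set
\begin{equation}\label{eq:params}
T=N^{1/10000},\qquad Q=T^{1/20},\qquad z=Q^{1/u},\qquad A=z^{1/8}=:N^{2\theta}.
\end{equation}
This defines $\theta$. It suffices to bound the number of exceptions in $[N,2N]$ under the assumption that $|b(C)|\le A$ on $\cF$. Indeed, \eqref{eq:few} then gives
\begin{equation}\label{eq:Wup}
|\cF|\ll A^2,\qquad W\ll A\log N.
\end{equation}
So in Theorem \ref{thm:F} we may discard $n\le N^{1/2}$ and treat the rest dyadically.

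We may assume that $W$, and hence $N$, is large. At the cost of halving $W$, we may also assume that
\begin{equation}\label{eq:sign}
\text{all curvatures in $\cF$ have the same sign.}
\end{equation}

Our family is
\[
\fF:=\{\ff=(C,\alpha):C\in\cF,\ \alpha\in\Lambda_C\text{ primitive},\ T<|\alpha|^2\le T^2\}.
\]
For $\ff\in\fF$ we write
\[
a=b(C),\qquad b=|\alpha|^2-a\asymp|\alpha|^2,\qquad \Lambda_\ff=\Lambda(C,\alpha).
\]
Primed letters refer to a second element $\ff'$. Give $\ff$ probability proportional to $|\alpha|^{-2}$. We write $\PP$ and $\E$ for probability and expectation, with $\ff$ and $\ff'$ independent. By \eqref{eq:harm}, the normalizing constant is $\asymp W\gg|\cF|/A$. Together with the divisor bound, this gives
\begin{equation}\label{eq:atoms}
\PP(\{\ff\})\asymp\frac1{Wb},\qquad \PP(b=b_0)\ll\frac{AT^\vep}{b_0}\quad(b_0\ge1).
\end{equation}
Moreover, if $\phi_C$ is a function on $\Lambda_C/m\Lambda_C$ bounded by one, then
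\begin{equation}\label{eq:ens}
\E\,\phi_C(\alpha)=\sum_{C\in\cF}w_C\av(\phi_C)+O(Am^2T^{-1/3}).
\end{equation}
Here the weights $w_C$ are proportional to the radii and add up to one.

Define
\[
X_\ff(n):=\frac\pi6\,\psi(b)\,\#\{\beta\in\Lambda_\ff\text{ visible}:|\beta|^2=n+b\},
\qquad \cR(n):=\E X_\ff(n).
\]
By Lemma \ref{lem:step}, if $\cR(n)\ne0$ then $n\in\sB_2(C)$ for some $C\in\cF$.

\subsection{Decomposition into Main and Error Terms}\

From here through \S\ref{sec:diag}, $q$ is squarefree. Put
\[
\rho_{\ff,p}(n):=\sigma_{\Lambda_\ff,p}(n+b)-1,\qquad
\rho_{\ff,q}:=\prod_{p\mid q}\rho_{\ff,p}.
\]
Each $\rho_{\ff,p}$ has mean zero, and $|\rho_{\ff,q}|\le7^{\omega(q)}\ll q$.

Fix a smooth function $0\le F\le1$ supported in $[-1,1]$ and equal to one on $[-1/2,1/2]$. Let $\lambda_q=F(\log q/\log Q)$ if all prime factors of $q$ are at most $z$, and $\lambda_q=0$ otherwise. Thus $\lambda_q=1$ for $q\le z$, and $\lambda_q=0$ for $q>Q$. Set
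\begin{equation}\label{eq:decomp}
M_\ff:=\sum_q\lambda_q\rho_{\ff,q},\qquad \cM:=\E M_\ff,\qquad \cE:=\cR-\cM.
\end{equation}

\begin{thm}\label{thm:ME}
For all but $O(N/W)$ admissible $n\in[N,2N]$,
\begin{equation}\label{eq:Mlow}
\cM(n)\gg W^{-\vep}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:Evar}
\sum_{N\le n\le2N}\cE(n)^2\ll N/W.
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:F} assuming Theorem \ref{thm:ME}]
If $\cR(n)=0$ and \eqref{eq:Mlow} holds, then $|\cE(n)|\gg W^{-\vep}$. By \eqref{eq:Evar}, this happens for $O(NW^{-1+2\vep})$ values of $n\in[N,2N]$.
\end{proof}

To prove \eqref{eq:Evar}, fix a smooth $\Upsilon\ge0$ of integral one, supported in $[1/2,3]$ and positive on $[1,2]$. For real sequences put
\[
\langle G,H\rangle:=\frac1N\sum_n\Upsilon(n/N)G(n)H(n).
\]
Then $\langle\cE,\cE\rangle=\mathcal I^{(\ne)}+\mathcal I^{(=)}$, where
\begin{equation}\label{eq:I}
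\mathcal I^{(\ne)}:=\E\,\bo_{b\ne b'}\langle X_\ff-M_\ff,X_{\ff'}-M_{\ff'}\rangle,
\end{equation}
and $\mathcal I^{(=)}$ is the same expression with $b=b'$. Both are $O(1/W)$, by Theorems \ref{thm:off} and \ref{thm:diag} below.

\section{Some Lemmata}\label{sec:lems}

\subsection{A Counting Statement}\

For $h\ne0$, consider the quadric $\beta\bar\beta-\beta'\bar\beta'=h$. Its $p$-adic measure is
\[
\cL_{h,p}(\phi):=\lim_{j\to\infty}p^j
\int_{\substack{(\beta,\beta')\in\Z_p[i]^2\\ \beta\bar\beta-\beta'\bar\beta'\equiv h\ (p^j)}}\phi.
\]
This has mass $O(1)$, and mass $1-p^{-2}$ if $p\nmid2h$. Let $\cL_h$ be the product measure, which can be applied to any periodic function on $\Z[i]^2$. Let $\cL_\infty$ be the analogous real measure on the cone $|\beta|=|\beta'|$, so that
\begin{equation}\label{eq:Linf}
\cL_\infty\big(G(|\beta|^2)H(|\beta'|^2)\big)=\pi^2\int_0^\infty GH.
\end{equation}
The method in the next lemma goes back to Estermann \cite{Es}. We give the proof because we need polynomial uniformity.

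\begin{lem}\label{lem:det}
Fix $\Phi\in C_c^\infty(\C^2\setminus\{0\})$. Let $1\le|h|\le N$, and let $\phi$ be a function on $(\Z[i]/m\Z[i])^2$ bounded by one. Then
\[
\sum_{|\beta|^2-|\beta'|^2=h}\phi(\beta,\beta')\,
\Phi\Big(\frac\beta{\sqrt N},\frac{\beta'}{\sqrt N}\Big)
=N\cL_\infty(\Phi)\cL_h(\phi)+O_\Phi\big(|mh|^9N^{4/5}\big).
\]
\end{lem}

\begin{proof}
Write $\beta=s+it$ and $\beta'=s'+it'$. In the variables
\[
x=(s+s',\ t'+t,\ t'-t,\ s-s')
\]
the equation becomes $x_1x_4-x_2x_3=h$, and $\phi$ becomes a function modulo $2m$. The Jacobians at $2$ and at $\infty$ cancel. So it is enough to treat the new equation in one class $x\equiv\xi\pmod m$, with error $O(|mh|^5N^{4/5})$. Using a partition of unity and the symmetries of the determinant, we may assume that $|x_3|\asymp1$ on the support of $\Phi$.

Fix $x_3=r\equiv\xi_3\pmod m$, with $|r|\asymp\sqrt N$. Put $K=m|r|$ and $v=h+r\xi_2$. The remaining conditions are
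\begin{equation}\label{eq:cong}
x_1\equiv\xi_1,\quad x_4\equiv\xi_4\pmod m,\qquad x_1x_4\equiv v\pmod K.
\end{equation}
After eliminating $x_2$, the weight is $\Phi_r(x_1/\sqrt N,x_4/\sqrt N)$, where $\Phi_r$ has uniformly bounded support and derivatives. By Poisson summation, the contribution of $r$ is
\[
\frac N{K^2}\sum_{j=(j_1,j_4)\in\Z^2}\widehat{\Phi_r}\big(j\sqrt N/K\big)\,\cS(j),
\]
where $\cS(j)$ is the sum of $e_K(j_1x_1+j_4x_4)$ over the solutions of \eqref{eq:cong} modulo $K$.

\emph{Nonzero frequencies.} Detecting the first two conditions in \eqref{eq:cong} by characters shifts $j$ by elements of $r\Z^2$. Without those conditions, sorting by $d=(x_1,K)$ expresses the sum through Kloosterman sums, as
\[
\sum_{d\mid(K,v,j_4)}d\,S(j_1,j_4v/d^2;K/d).
\]
We have $(v,K)\le|mh|$. If $j\ne0$ and $j'\equiv j\pmod r$, then also $(j_1',j_4'v,K)\le|mh||j|$. Weil's bound $S(x,y;K)\ll K^{1/2+\vep}(x,y,K)^{1/2}$, see \cite[Corollary 11.12]{IK}, now gives
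\[
\cS(j)\ll K^{1/2+\vep}|mh||j|^{1/2}.
\]
Since $\widehat{\Phi_r}(j\sqrt N/K)\ll(1+|j|/m)^{-3}$, the nonzero frequencies contribute $O(m^3|h|N^{3/4+\vep})$ after summing over $r$.

\emph{The zero frequency.} This contributes $N|r|^{-1}\widehat{\Phi_r}(0)\prod_pg_p(r)$, where
\[
g_p(r):=\frac{\bo_{r\in\xi_3+m\Z_p}}{|r|_p}
\vol\{(x_1,x_4)\in(\xi_1,\xi_4)+m\Z_p^2:\ x_1x_4\in h+r\xi_2+mr\Z_p\}.
\]
The measure on the quadric is $dx_1\,dx_3\,dx_4/|x_3|_p$, so $\int_{\Z_p}g_p$ is the $p$-adic measure of our class.

For $p\nmid mh$ we have $g_p(r)=1-\bo_{p\mid r}/p$. Now let $p\mid mh$. The distribution of $x_1x_4$ on the box is invariant under multiplication by $1+pm\Z_p$, so $g_p$ is constant on $pmh\Z_p$. Outside this set, $|r|_p$ and the coset $r\xi_2+mr\Z_p$ depend only on $r$ modulo $pm^2h\Z_p$. Hence $\prod_{p\mid mh}g_p$ has period $|mh|^3$ and is at most $|mh|^2$.

Expand the other factors as $\sum_{d\mid r,\,(d,mh)=1}\mu(d)/d$. For any interval $J$ in the range of $r$, we obtain
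\[
\sum_{r\in J}\prod_pg_p(r)=|J|\prod_p\int g_p+O(|mh|^5\log N).
\]
The function $r\mapsto N|r|^{-1}\widehat{\Phi_r}(0)$ has total variation $O(\sqrt N)$ and integral $N\cL_\infty(\Phi)+O(|h|)$. Partial summation completes the proof.
\end{proof}

\subsection{Local Analysis Statements}\

The first lemma says that, from any circle, two tangencies reach every admissible class locally.

\begin{lem}\label{lem:tau}
For fixed $C$, the function $\rho_{\ff,p}$ depends only on the class of $\alpha$ in $\Lambda_C/p^*\Lambda_C$. Let $\tau_{C,p}$ be its average over the primitive classes. Then $\tau_{C,p}$ has period $p^*$ and mean zero. There is an absolute constant $c_0$ such that
\begin{equation}\label{eq:tau}
|\tau_{C,p}(n)|\le c_0/p\quad(n\in\Z),\qquad
1+\tau_{C,p}(n)\ge1/c_0\quad(n\in\sA).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:law}, $\rho_{\ff,p}$ is determined by $b$ modulo $p^*$ and by the image of $\Lambda_\ff$ in $\Z[i]/p^*\Z[i]$. The class of $\alpha$ determines both, since it determines $\delta$ in \eqref{eq:child} modulo $\Z\alpha+p^*\Lambda_C$. The period and the mean are inherited from $\rho_{\ff,p}$.

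The form of $C$ is primitive. So for each $x$,
\begin{equation}\label{eq:2p}
|\alpha|^2\equiv x\pmod p\quad\text{for at most $2p$ classes }\alpha\in\Lambda_C/p\Lambda_C.
\end{equation}
Also $\rho_{\ff,p}(n)\ll1/p$ unless $b\equiv0$ or $b\equiv-n\pmod p$. This proves the first bound in \eqref{eq:tau}, and hence the second for large $p$.

For the remaining primes, note that the nonzero values of $\sigma_{\Lambda,p}$ are at least $1/2$. So it suffices to find one primitive class $\alpha$ with $\sigma_{\Lambda_\ff,p}(n+b)>0$.

If $p\ge5$, then $b$ takes at least two nonzero values modulo $p$. We choose one different from $-n$.

For $p=2,3$, apply Lemma \ref{lem:law} first to $\Lambda_C$ and then to $\Lambda_\ff$. Write $x\to y$ if, starting from any circle with curvature $x$ modulo $p^*$, one step gives the residue $y$ with positive probability. Modulo $3$, with residues $\{0,r\}$, we have
\[
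0\to r,\qquad r\to0,r.
\]
Modulo $8$, with residues $\{0,4,r\}$ and $r\in\{1,5\}$, we have
\[
0,4\to r,\qquad r\to0,4,r.
\]
In the first arrow of each line, the new curvature is a unit, and so must be congruent to $r$. Modulo $8$, with residues $\{2,3,6,7\}$, we have
\[
2,6\to3,7,\qquad 3\to2,6,7,\qquad 7\to2,3,6.
\]
In each case, every admissible residue leads to every admissible residue in exactly two steps.
\end{proof}

For $\ff,\ff'\in\fF$, put
\[
\fs(q):=\prod_{p\mid q}\int_{\Z_p}\rho_{\ff,p}\,\rho_{\ff',p}.
\]

\begin{lem}\label{lem:tail}
If $b\ne b'$, then $\sum_{q>z}|\fs(q)|\ll z^{-1/2}T^\vep(b,b')^{1/2}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:law}, $\fs(p)\ll p^{-2}$ if $p\nmid bb'(b-b')$. If $p\nmid b$ then $\int|\rho_{\ff,p}|\ll1/p$, so $\fs(p)\ll1/p$ whenever $p\nmid(b,b')$. In all cases $\fs(p)\ll1$. Now bound the sum by $z^{-1/2}\prod_p(1+p^{1/2}|\fs(p)|)$.
\end{proof}

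\section{The Main Term}\label{sec:mainterm}

We prove \eqref{eq:Mlow}. By \eqref{eq:ens}, Lemma \ref{lem:tau} and the Chinese remainder theorem,
\begin{equation}\label{eq:Mis}
\cM(n)=\sum_{C\in\cF}w_C\sum_q\lambda_q\prod_{p\mid q}\tau_{C,p}(n)+O(AQ^4T^{-1/3}).
\end{equation}
The error is $O(1/W)$, by \eqref{eq:params} and \eqref{eq:Wup}. The smooth cutoff lets us compare the inner sum with an Euler product, for each individual $n$.

\begin{lem}\label{lem:trunc}
If $u$ is a sufficiently large absolute constant, then for all $n\in\sA$,
\[
\sum_q\lambda_q\prod_{p\mid q}\tau_{C,p}(n)\ge\frac12\,\Pi_C(n),
\qquad \Pi_C(n):=\prod_{p\le z}\big(1+\tau_{C,p}(n)\big)>0.
\]
\end{lem}

\begin{proof}
Write $F(x)=\int\widetilde F(t)e^{itx}\,dt$, where $\widetilde F$ decays rapidly and has integral one. The sum equals $\Pi_C(n)\int\widetilde F(t)G(t)\,dt$, with
\[
G(t)=\prod_{p\le z}\left(1+\frac{\tau_{C,p}(n)}{1+\tau_{C,p}(n)}\big(p^{it/\log Q}-1\big)\right).
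\]
Since $\log Q=u\log z$, Mertens' estimates give
\[
\sum_{p\le z}\frac1p\min\Big(2,\frac{|t|\log p}{\log Q}\Big)\ll\log(1+|t|/u).
\]
By \eqref{eq:tau}, it follows that $|G(t)-1|\le(1+|t|/u)^{c_1}-1$ with $c_1$ absolute. Thus the integral is $1+O(1/u)$.
\end{proof}

Now put $S_C(n)=\sum_{W<p\le z}\tau_{C,p}(n)$. By \eqref{eq:tau}, for admissible $n$,
\[
\log\Pi_C(n)=\sum_{p\le z}\tau_{C,p}(n)+O(1)\ge-c_0\log\log W-|S_C(n)|-O(1).
\]
The $\tau_{C,p}$ have mean zero and coprime periods, so
\[
\sum_{N\le n\le2N}S_C(n)^2\ll N\sum_{p>W}p^{-2}+z^2\ll N/W.
\]
Therefore $\sum_Cw_CS_C(n)^2\le1/2$ for all but $O(N/W)$ values of $n$. For such $n$, the circles with $|S_C(n)|\le1$ have total weight at least $1/2$. If $n$ is admissible, the other circles contribute positively to \eqref{eq:Mis}, by Lemma \ref{lem:trunc}. As $W$ is large, we conclude that $\cM(n)\gg(\log W)^{-c_0}$. This proves \eqref{eq:Mlow}.

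\section{Error Term I: Case $b\ne b'$}\label{sec:off}

\begin{prop}\label{prop:off}
If $b\ne b'$, then
\[
\langle X_\ff-M_\ff,X_{\ff'}-M_{\ff'}\rangle=\sum_q(1-\lambda_q)^2\fs(q)+O(1/T).
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:equi} to $\Z[i]$ and the function $\bo_{\Lambda_\ff}(\beta)\rho_{\ff',q}(|\beta|^2-b)$. This has period $8bq$, and its average over the primitive classes is $\fs(q)/\psi(b)$. Partial summation gives
\[
\langle X_\ff,M_{\ff'}\rangle=\sum_q\lambda_q\fs(q)+O(T^7N^{-1/3}).
\]
The same holds with $\ff$ and $\ff'$ interchanged. Orthogonality of the periodic functions for distinct $q$ gives
\[
\langle M_\ff,M_{\ff'}\rangle=\sum_q\lambda_q^2\fs(q)+O(Q^6/N).
\]
So it remains to show that
\begin{equation}\label{eq:XX}
\langle X_\ff,X_{\ff'}\rangle=\prod_p(1+\fs(p))+O(1/T).
\end{equation}

The left side counts visible $\beta\in\Lambda_\ff$, $\beta'\in\Lambda_{\ff'}$ with
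\[
|\beta|^2-|\beta'|^2=h:=b-b',\qquad 0<|h|\ll T^2.
\]
Its normalizing factor is $(\pi/6)^2\psi(b)\psi(b')/N\ll T^5/N$. With total error $O(T^7N^{-1+\vep})$, we may replace the weight by $\Upsilon(|\beta|^2/N)\Upsilon_1(|\beta'|^2/N)$. Here $\Upsilon_1$ is a fixed smooth cutoff equal to one on $[0,4]$.

Detect visibility by $\sum_{d\mid\beta}\sum_{d'\mid\beta'}\mu(d)\mu(d')$, and put $U=N^{1/200}$. By the divisor bound, the terms with $\max(d,d')>U$ contribute $O(T^5N^\vep/U)$. To the other terms we apply Lemma \ref{lem:det} with $m=bb'dd'$, making a total error
\[
\ll T^5U^2(T^6U^2)^9N^{-1/5}.
\]

Next we complete the sums over $d$ and $d'$ in the main term. For $p\nmid2h$, the conditions $p\mid\beta$ and $p\mid\beta'$ are incompatible, and each has $\cL_{h,p}$-measure at most $2p^{-2}$. So for squarefree $d,d'$, the set where $d\mid\beta$ and $d'\mid\beta'$ has $\cL_h$-measure $O(|h|^5(dd')^{-3/2})$. Completing the sums therefore costs $O(T^{15}U^{-1/2})$. By \eqref{eq:params}, all the errors so far are $O(1/T)$.

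The completed sum is the product over $p$ of
\[
\cL_{h,p}\big(\Lambda_{\ff,p}^{\rm vis}\times\Lambda_{\ff',p}^{\rm vis}\big)
=\vol(\Lambda_{\ff,p}^{\rm vis})\vol(\Lambda_{\ff',p}^{\rm vis})
\int_{\Z_p}(1+\rho_{\ff,p})(1+\rho_{\ff',p}).
\]
The last integral is $1+\fs(p)$. By \eqref{eq:vol} and \eqref{eq:Linf}, the remaining constants cancel the normalization. This proves \eqref{eq:XX}.
\end{proof}

\begin{thm}\label{thm:off}
We have $\mathcal I^{(\ne)}\ll1/W$.
\end{thm}

\begin{proof}
By \eqref{eq:atoms}, $\PP(d\mid b')\ll AT^\vep/d$. Summing over $d\mid b$ gives $\E\,(b,b')^{1/2}\ll AT^\vep$. Since $\lambda_q=1$ for $q\le z$, Proposition \ref{prop:off} and Lemma \ref{lem:tail} give
\[
\mathcal I^{(\ne)}\ll z^{-1/2}AT^\vep+T^{-1}\ll A^{-2}.
\]
This suffices by \eqref{eq:Wup}.
\end{proof}

\section{Error Term II: Case $b=b'$}\label{sec:diag}

Since $M_\ff\ll Q^2$ and $\langle X_\ff,1\rangle\ll1$, the terms of $\mathcal I^{(=)}$ involving $M_\ff$ or $M_{\ff'}$ contribute
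\begin{equation}\label{eq:easy}
\ll Q^4\,\PP(b=b')\ll Q^4AT^{-1+\vep}\ll1/W.
\end{equation}
For the remaining term we must count pairs of vectors of equal length.

Let $\iota$ range over the eight maps $\beta\mapsto i^j\beta$ and $\beta\mapsto i^j\bar\beta$. Given $\ff$, let $\cK(\ff)$ be the set of visible $\kappa$, coprime to $b$ and with $|\kappa|^2\le2\sqrt N$, for which
\begin{equation}\label{eq:rot}
\iota\Lambda_{\ff'}=\bar\kappa^2\Lambda_\ff+b\Z[i]
\end{equation}
for some $\iota$ and some $\ff'\in\fF$ with $b'=b$.

\begin{lem}\label{lem:rot}
We have
\begin{equation}\label{eq:rotbd}
\E\,\bo_{b=b'}\langle X_\ff,X_{\ff'}\rangle\ll
\frac1W\,\E\bigg[\frac{\psi(b)^2}{b^2}\sum_{\kappa\in\cK(\ff)}\frac1{|\kappa|^2}\bigg].
\end{equation}
\end{lem}

\begin{proof}
Let $\beta\in\Lambda_\ff$ and $\beta'\in\Lambda_{\ff'}$ be visible, with $|\beta|^2=|\beta'|^2\le4N$. After their greatest common divisor is removed, they are conjugate up to a unit. So for some $\iota$,
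\[
\beta=\kappa\nu,\qquad \iota\beta'=\bar\kappa\nu.
\]
Composing $\iota$ with conjugation interchanges the roles of $\kappa$ and $\nu$, so we may assume $|\kappa|\le|\nu|$. Both factors are visible and coprime to $b$. Since $\bar\kappa^2\beta=|\kappa|^2\iota\beta'$, relation \eqref{eq:rot} follows from \eqref{eq:gen}. Thus $\kappa\in\cK(\ff)$.

Fix $\ff$, $\kappa$ and $\iota$. Then \eqref{eq:rot} determines $\Lambda_{\ff'}$. The vector $\alpha'$ is primitive in this lattice and has $|\alpha'|^2\le2b$, so it has $O(1)$ possible values by \eqref{eq:prim}. By Lemmas \ref{lem:step} and \ref{lem:six}, there are $O(1)$ choices of $\ff'$. Each has probability $O(1/(Wb))$.

Finally, $\nu$ is primitive in the lattice $\{\nu:\kappa\nu\in\Lambda_\ff\}$ of index $b$. By \eqref{eq:prim}, it has $O(N/(b|\kappa|^2))$ possible values. Multiplying by the normalizing factor, which is $O(\psi(b)^2/N)$, gives the claim.
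\end{proof}

The trivial bound for the sum over $\kappa$ is $O(\log N)$. When $\cF$ is a single circle, this would cancel the whole saving. We now remove this loss.

\begin{prop}\label{prop:rot}
The expectation on the right of \eqref{eq:rotbd} is $O(1)$.
\end{prop}

\begin{proof}
\emph{Large $\kappa$.} Suppose $|\kappa|^2>A^3$. By \eqref{eq:Wup} and the divisor bound, there are $O(A^2T^\vep)$ pairs $(\iota,\ff')$ with $b'=b$. For each pair, \eqref{eq:rot} determines $\kappa^2$ in the group
\[
(\Z[i]/b\Z[i])^\times/(\Z/b\Z)^\times.
\]
This group has $O(\omega(b))$ generators, so $\kappa$ lies in one of $O(T^\vep)$ classes. Each class is contained in a lattice of index $b$. By \eqref{eq:prim} and dyadic summation, these $\kappa$ contribute
\[
\ll A^2T^\vep\big(A^{-3}+T^{-1}\log N\big)\ll1.
\]

\emph{Small $\kappa$.} Suppose $m:=|\kappa|^2\le A^3$, and choose $\iota$ and $\ff'$ as in \eqref{eq:rot}. Both $\bar\kappa^2\alpha$ and $\iota\alpha'$ lie in $\iota\Lambda_{\ff'}$, which has index $b$. Hence
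\begin{equation}\label{eq:xj}
\overline{\iota\alpha'}\,\bar\kappa^2\alpha=x+ijb
\end{equation}
with integers $x$ and $j$, where $|j|\le2m$. Taking norms gives
\begin{equation}\label{eq:conic}
x^2=m^2(b+a)(b+a')-j^2b^2.
\end{equation}
As a polynomial in $b$, the right side has discriminant
\[
m^2\big(m^2(a-a')^2+4j^2aa'\big).
\]
By \eqref{eq:sign}, this vanishes only when $a=a'$ and $j=0$.

Suppose first that it does not vanish. Then \eqref{eq:conic} is a nondegenerate conic in $(b,x)$. By Jarn\'ik's theorem \cite{Ja}, a strictly convex arc in a square of side $L\ge1$ contains $O(L^{2/3})$ lattice points. So for fixed $(m,j,a,a')$, at most $O((A^3B)^{2/3})$ values $b\in[B,2B]$ occur. There are $O(A^8)$ such quadruples. By \eqref{eq:atoms}, the probability that $b$ occurs for at least one of them is
\[
\ll A^{11}T^{-1/3+\vep}\ll T^{-1/4}.
\]
On this event, the trivial bound $O(T^\vep)$ for the contribution of all small $\kappa$ is enough.

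Outside this event, every small $\kappa$ has $a=a'$ and $j=0$. Then $|\alpha|=|\alpha'|$, and \eqref{eq:xj} gives $\bar\kappa\alpha=\pm\kappa\,\iota\alpha'$. Since $\kappa$ is visible, the greatest common divisor of $\kappa$ and $\bar\kappa$ divides $1+i$. Hence $\kappa\mid(1+i)\alpha$. As $|\alpha|^2=a+b$, these $\kappa$ contribute
\[
\ll\E\prod_{p\mid b(a+b)}(1+1/p)^4
\ll\E\sum_{d\mid b(a+b)}\frac{\mu(d)^2}{d^{1/2}}.
\]
The terms with $d>A$ total $O(T^\vep A^{-1/2})$. For squarefree $d\le A$, \eqref{eq:ens} and \eqref{eq:2p} give
\[
\PP\big(d\mid b(a+b)\big)\le6^{\omega(d)}/d+O(A^3T^{-1/3}).
\]
The resulting sum over $d$ is bounded.
\end{proof}

Combining \eqref{eq:easy}, Lemma \ref{lem:rot} and Proposition \ref{prop:rot} yields the last estimate we need.

\begin{thm}\label{thm:diag}
We have $\mathcal I^{(=)}\ll1/W$.
\end{thm}

Theorems \ref{thm:off} and \ref{thm:diag} give \eqref{eq:Evar}. This establishes Theorem \ref{thm:ME}, and with it Theorems \ref{thm:F} and \ref{thm:main}.

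\section{Sharpness}\label{sec:sharp}

We prove Theorem \ref{thm:sharp}. Implied constants may now depend on $k$.

If $V\to\infty$, choose $D$ attaining the maximum, and apply Theorem \ref{thm:main} to
\[
\sB_{k-d(C,D)}(D)\subset\sB_k(C).
\]
For the converse, we show that the multiples of certain integers are underrepresented.

\begin{prop}\label{prop:upper}
Fix a squarefree $q$ composed of primes $p\equiv1\pmod4$. If $V$ stays bounded as $N\to\infty$, then
\[
\#\{1\le n\le N:n\in\sB_k(C),\ q\mid n\}\le O\big(NV/\psi(q)\big)+o(N).
\]
The implied constant in the first term is independent of $q$.
\end{prop}

\begin{proof}
Let $C=D_0,D_1,\dots,D_\ell$ be a shortest path, with $1\le\ell\le k$. Denote its curvatures by $b_0,\dots,b_\ell$, and suppose $1\le b_\ell\le N$.

We cannot have $b_{j-1}<b_j\ge b_{j+1}$. Otherwise $b_j>0$, and the vectors $\alpha,\beta\in\Lambda_{D_j}$ corresponding to $D_{j-1},D_{j+1}$ satisfy $|\alpha||\beta|<2b_j$. They are then parallel or form a basis. So $D_{j-1}$ and $D_{j+1}$ coincide or touch, contrary to minimality. Hence for some $j$,
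\[
b_0\ge\dots\ge b_j<b_{j+1}<\dots<b_\ell.
\]
By \eqref{eq:nbrs}, there are $O(1)$ choices for $D_0,\dots,D_j$.

Suppose that $j\ge\ell-1$, or that $D_{\ell-2}$ is the outer circle and $b_{\ell-1}<2|b_{\ell-2}|$. Then there are $O(1)$ choices for $D_{\ell-1}$. Each yields $o(N)$ curvatures, because $b_\ell+b_{\ell-1}$ is a sum of two squares. This bound is uniform in the shift, since a sum of two squares avoids $p-1$ classes modulo $p^2$ for each $p\equiv3\pmod4$.

In all other cases $D_{\ell-1}$ is round, by \eqref{eq:round}, and has curvature at most $N$. It is reached from $D_j$ by $s$ steps of increasing curvature, where $1\le s\le k-1-j$. Let $B\le N$. By \eqref{eq:nbrs} and induction on $s$, such steps lead to $O(B(\log N)^{s-1}/|b_j|)$ circles of curvature at most $B$. Thus the number of possible $D_{\ell-1}$ with curvature at most $B$ is
\begin{equation}\label{eq:cand}
\ll BV/\log N.
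\end{equation}

Consider one of these circles, with curvature $b$ and lattice $\Lambda$. For $p\equiv1\pmod4$, exactly $p-1$ of the $p^2-1$ primitive classes of $\Lambda/p\Lambda$ satisfy $|\beta|^2\equiv b\pmod p$. Indeed, the norm form is split modulo $p$ if $p\nmid b$, and has rank one if $p\mid b$. By Lemma \ref{lem:equi}, the number of its neighbors whose curvature is at most $N$ and divisible by $q$ is
\[
\ll\frac N{b\,\psi(q)}+q^2(N/b)^{2/3}.
\]
Summing with \eqref{eq:cand} gives $O(NV/\psi(q)+q^2NV/\log N)$, as required.
\end{proof}

If $V\to0$, take $q=1$ to see that the proportion tends to zero.

If $V$ does not tend to infinity, pass to a subsequence on which it is bounded. The sum of $1/p$ over $p\equiv1\pmod4$ diverges, so $\psi(q)/q$ can be made arbitrarily large. Choose $q$ so that the first term in Proposition \ref{prop:upper} is at most $N/(48q)$. There are at least $N/(24q)-1$ admissible multiples of $q$ in $[1,N]$. Hence a positive proportion of the admissible integers is missing from $\sB_k(C)$ along the subsequence. This proves Theorem \ref{thm:sharp}. \qed

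\end{document}
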